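# Single-centred invariants and the generators of cohomological Hall algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the cohomological Hall algebra (CoHA) of an arbitrary quiver with potential, with no symmetry assumption, using the intersection complexes of the moduli spaces of semisimple representations. For a generic potential the nilpotent CoHA is an explicit shuffle algebra. Its minimal generators give a geometric definition of the single-centred invariants of Manschot, Pioline and Sen, and we prove their Coulomb branch formula for refined Donaldson–Thomas invariants of all quivers. We also prove the nilpotent form of the Gaiotto–Grygoryev–Li conjecture for quivers with a reddening sequence, and we disprove Davison's modified conjecture in general.

## 1. Introduction

### 1.1 Background

Let $\mathcal H_{Q,W}$ be the CoHA of a quiver with potential [KS1]. It is *spherically generated* if it is generated by the components of total dimension one. Let $\mathcal S_Q\subset\mathcal H_{Q,0}$ be the subalgebra that these components generate.

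Gaiotto, Grygoryev and Li [GGL] conjectured that $\mathcal H_{Q,W}\cong\mathcal S_Q$ whenever $W$ is infinitely mutable, that is, non-degenerate in the sense of [DWZ]. Davison [Da] found an extra generator for the Markov quiver in dimension $(1,1,1)$. He proposed instead that every quiver without loops or 2-cycles has *some* infinitely mutable potential with spherically generated CoHA. The current version of [GGL] adopts this conjecture. The underlying problem is to find the generators of $\mathcal H_{Q,W}$.

An older problem turns out to have the same answer. Manschot, Pioline and Sen [MPS1, MPS2, MPS3] conjectured that their *Coulomb branch formula* expresses the BPS invariants of a quiver with generic potential, in every chamber, through *single-centred invariants* $\Omega_S(d)$. These should depend neither on the stability condition nor on the refinement variable $y$. They asked for an independent mathematical definition of $\Omega_S$ [MPS3, §1].

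To my knowledge, the best previous results are as follows.

- Structure theorems for CoHAs in terms of intersection cohomology need the Euler form to be symmetric on the dimension vectors involved [Ef, MR, DM]. Their extensions to stacks also assume symmetry [He, BDIKP].
- The Coulomb branch formula is known for acyclic quivers [MPS2]. It has been checked for abelian cyclic quivers and other examples [BBdBEV, LWY, MPS1]. With oriented cycles it has remained conjectural; see [BMP].
- For quivers with a reddening sequence, the numerical stability and cluster scattering diagrams agree, by Mou [Mo] and independently Qin.

### 1.2 Definitions

Let $Q$ be a finite quiver with vertex set $I$. Put $\Gamma=\mathbb N^I\setminus\{0\}$, $|d|=\sum_i d(i)$, and

$$\chi(d,e)=\sum_i d(i)e(i)-\sum_{a:i\to j}d(i)e(j),\qquad \langle d,e\rangle=\chi(e,d)-\chi(d,e).$$

Let $M_d$ be the affine variety of semisimple $d$-dimensional representations, and let $0\in M_d$ be the point where all arrows vanish. If a simple representation of dimension $d$ exists, then $\dim M_d=1-\chi(d,d)$, and $IC_d$ denotes the perverse intersection complex of $M_d$. Otherwise put $IC_d=0$.

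Normalise vanishing cycles $\phi$ to be perverse exact. We treat two versions of the theory, each given by a functor $F$ on complexes on $M_d$.

- **Nilpotent version.** The potential $W=\sum_c w_c\,c$ is convergent, meaning $|w_c|\le R^{\mathrm{length}(c)}$ for some $R$, and $F(K)=H^*(i_0^!\phi_{\operatorname{Tr}W}K)$.
- **Global version.** The potential is polynomial, and $F(K)=\bigoplus_{a\in\mathbb C}H^*(M_d,\phi_{\operatorname{Tr}W-a}K)$.

For a graded space $N$ write $\operatorname{ch}N=\sum_k\dim N^k(-y)^k$. Define

$$V_d=F(IC_d),\qquad E_d=V_d[\chi(d,d)-1],\qquad \Omega_S(d;y)=\operatorname{ch}V_d .$$

No stability condition enters this definition.

For $\mathbf d=(d_1,\dots,d_n)\in\Gamma^n$, let $J(\mathbf d)\subset\mathbb Q(u_1,\dots,u_n)$ be the $\mathbb Q[u_1,\dots,u_n]$-module generated by the products

$$\prod_{i\prec j}(u_j-u_i)^{-\chi(d_i,d_j)},$$

where $\prec$ runs over the total orders of $\{1,\dots,n\}$ and $\deg u_i=2$. Write $\kappa_{\mathbf d}$ for the product attached to the usual order. Set

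$$\operatorname{Sh}(E)=\bigoplus_{n\ge0}\Big(\bigoplus_{\mathbf d\in\Gamma^n}J(\mathbf d)\otimes E_{d_1}\otimes\dots\otimes E_{d_n}\Big)^{\mathfrak S_n}.$$

The product of elements $f,g$ of lengths $n,m$ is the sum over $(n,m)$-shuffles of $(f\otimes g)\prod_{i\le n<j}(u_j-u_i)^{-\chi(d_i,d_j)}$. All tensor products obey the Koszul sign rule. If $E_d=\mathbb Q$ for $|d|=1$ and $E_d=0$ otherwise, then $\operatorname{Sh}(E)=\mathcal S_Q$ by [KS1, §2].

### 1.3 Results

**Theorem A.** Let $(Q,W)$ be arbitrary, in either version.

1. The algebra $\mathcal H_{Q,W}$ is generated by subspaces $E_d\otimes\mathbb Q[u]$, $d\in\Gamma$. It is isomorphic to $\operatorname{Sh}(E)$ as a vector space graded by dimension vector and cohomological degree.
2. If $V_e$ is concentrated in degree $0$ for all $e\le d$, this is an isomorphism of algebras in dimension vectors $\le d$.

Let $n_d\ge0$ be the multiplicity of the cotangent fibre at $0$ in the characteristic cycle of $IC_d$.

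**Theorem B.** Consider the nilpotent version. For all $W$ outside a countable union of hypersurfaces, each $V_d$ is concentrated in degree $0$ and has dimension $n_d$. Hence $\mathcal H_{Q,W}\cong\operatorname{Sh}(E)$ as algebras. This algebra is independent of the generic $W$, and its space of minimal generators in dimension $d$ is a shift of $\mathbb Q[u]^{\oplus n_d}$.

**Theorem C.** For every $(Q,W)$, in either version, the refined BPS invariants in every chamber are given by the Coulomb branch formula with single-centred invariants $\Omega_S(d;y)$. For generic $W$ in the nilpotent version, $\Omega_S(d;y)=n_d$ is a non-negative integer independent of $y$.

The precise statement is Theorem 6.1. I read the Higgs branch index of [MPS3] as the refined Donaldson–Thomas invariant defined by vanishing cycles. I treat the Poincaré polynomial form of the conjecture, and not its refinement by Hodge numbers.

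**Theorem D.**

1. Suppose $Q$ has no loops or 2-cycles and admits a reddening sequence. Then the nilpotent CoHA is isomorphic to $\mathcal S_Q$ for every infinitely mutable $W$.
2. There is a quiver with eight vertices, without loops or 2-cycles, for which no infinitely mutable potential has a spherically generated CoHA, in either version.

## 2. Standard tools

Sheaves have rational coefficients. A *semisimple complex* is a direct sum of shifted simple perverse sheaves of geometric origin, bounded below and finite in each degree. Write ${}^pH(K)=\bigoplus_k{}^pH^k(K)[-k]$. The facts in this section are from [MR, DM].

**The Hall product.** The direct sum maps $\oplus:M_d\times M_e\to M_{d+e}$ are finite. So $A\odot B=\oplus_*(A\boxtimes B)$ is a perverse exact symmetric monoidal product that preserves semisimple complexes.

Let $p:\mathfrak M_d\to M_d$ be the map from the stack of representations, and put $\mathcal K_d=Rp_*\mathbb Q$. The stack $\mathfrak Y_{d,e}$ of short exact sequences is a vector bundle stack over $\mathfrak M_d\times\mathfrak M_e$ and is projective over $\mathfrak M_{d+e}$. Its Gysin map is an associative product

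$$\mathcal K_d\odot\mathcal K_e\to\mathcal K_{d+e}[-2\chi(d,e)].$$

**Approximation by projective maps.** Let $X_N$ be the moduli space of $d$-dimensional representations generated by $N$ marked vectors at each vertex. It is smooth, and projective over $M_d$. It is open in a vector bundle over $\mathfrak M_d$, with complement of fibrewise codimension tending to infinity with $N$.

Thus, in any bounded range of degrees, direct images to $M_d$ may be computed after base change to $X_N$. In particular $\mathcal K_d$ is a semisimple complex.

**Potentials.** The functor $F$ is symmetric monoidal by the Thom–Sebastiani theorem [Ma]. Vanishing cycles commute with $Rp_*$ by approximation, so $\mathcal H_{Q,W}=F(\mathcal K)$ as an algebra. We omit the customary shift of degrees by $\chi(d,d)$ and restore it in generating series.

**Wall-crossing.** Use the quantum torus $x^dx^e=(-y)^{\langle d,e\rangle}x^{d+e}$ over a ring with Adams operations $\psi_m$, where $\psi_my=y^m$. For a family $T=(T_d)$ of coefficients put

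$$\widehat T_d=\sum_{m\mid d}\frac{\psi_m(T_{d/m})}{m(y^m-y^{-m})}.$$

For $\zeta\in\mathbb R^I$, a series $Z=1+\sum Z_dx^d$ factors uniquely as $Z_+Z^\zeta Z_-$. Here the factors have constant term $1$, and their other terms have $\zeta(e)>0$, $\zeta(e)=0$ and $\zeta(e)<0$ respectively.

Call $\zeta$ *general for $d$* if $\zeta^\perp\cap\mathbb Q^I=\mathbb Qd$. Such $\zeta$ occur in every chamber of $d^\perp$. For them, define $\Omega^\zeta_e[Z]$ by $\log Z^\zeta=\sum_e\widehat\Omega^\zeta_e\,x^e$. The refined BPS invariants of $(Q,W)$ are the $\Omega^\zeta_d[Z_{Q,W}]$, where

$$Z_{Q,W}=\sum_d(-y)^{\chi(d,d)}\operatorname{ch}(\mathcal H_{Q,W,d})\,x^d .$$

Let $\mathsf K$ be the rational Grothendieck $\lambda$-ring of semisimple perverse sheaves of geometric origin on $\bigsqcup M_d$. Give $P[-k]$ the class $(-y)^k[P]$, and put $\mathcal Z=\sum_d(-y)^{\chi(d,d)}[\mathcal K_d]x^d$. Theorems A and B of [DM] say that $\mathcal Z^\zeta$ is the analogous series for the semistable stacks, and that

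$$\Omega^\zeta_d[\mathcal Z]=[R\pi_*IC^\zeta_d].\tag{1}$$

Here $\pi:M^\zeta_d\to M_d$ is the projective map from the semistable moduli space. The sheaf $IC_d^\zeta$ is its intersection complex, or zero if there is no stable representation. Applying $\operatorname{ch}F$ gives the corresponding statements for $Z_{Q,W}$.

## 3. Proof of Theorem A

Put $\mathcal I_d=IC_d[\chi(d,d)-1]$. It restricts to the constant sheaf in degree $0$ on the simple locus $M_d^s$. Define $\operatorname{Sh}(\mathcal I)$ as in §1.2, using $\odot$.

Let $\mathcal T$ be the tensor algebra on $\bigoplus_d\mathcal I_d\otimes\mathbb Q[u]$, with the degrees of the summand indexed by $\mathbf d$ raised by $\deg\kappa_{\mathbf d}$. There is an algebra morphism

$$\operatorname{sym}:\mathcal T\to\operatorname{Sh}(\mathcal I),\qquad f\mapsto\sum_{\sigma\in\mathfrak S_n}\sigma(\kappa_{\mathbf d}f).$$

It is surjective. Indeed, every invariant is a symmetrisation, and every generator of $J(\mathbf d)$ is a permutation of some $\kappa_{\mathbf d'}$.

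**Theorem 3.1.** There is an algebra morphism $\mu:\mathcal T\to\mathcal K$ such that ${}^pH(\mu)$ is surjective and has the same kernel as $\operatorname{sym}$. In particular ${}^pH(\mathcal K)\cong\operatorname{Sh}(\mathcal I)$.

*Proof.* **Step 1: the morphism.** Let $u\in H^2(\mathfrak M_d)$ be the first Chern class of the total tautological bundle, divided by $|d|$. Over $M_d^s$ the stack is a $\mathbb C^*$-gerbe, so $\mathcal K_d$ restricts there to the constant complex $\mathbb Q[u]$.

By semisimplicity there is a morphism $\mathcal I_d\to\mathcal K_d$ that restricts to the unit on $M_d^s$. Extend it $u$-linearly and then multiplicatively to obtain $\mu$. The image of $\mathcal I_d\otimes\mathbb Q[u]$ in ${}^pH(\mathcal K_d)$ is the sum of all simple summands not supported on $B=M_d\setminus M_d^s$.

**Step 2: surjectivity.** By induction on $|d|$, it suffices to show that the summands supported on $B$ lie in the image of the products from $\mathcal K_e\odot\mathcal K_{d-e}$, $0<e<d$.

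Work in a bounded range of degrees and base change to $\pi:X=X_N\to M_d$. Let $Y$ be the base change of $\bigsqcup_e\mathfrak Y_{e,d-e}$. It is smooth. Every non-simple representation has a proper non-zero subrepresentation, so the projective map $\nu:Y\to X_0=\pi^{-1}(B)$ is surjective.

We use weights in mixed Hodge modules [Sa]. The stalks of the cone of $\mathbb Q_{X_0}\to R\nu_*\mathbb Q_Y$ are the reduced cohomologies of non-empty projective varieties. So this cone has weights $\le0$. Dually, the cone of the map $R\nu_*\omega_Y\to\omega_{X_0}$ of dualising complexes has weights $\ge1$.

The complex $K=R\pi_*\omega_X$ is pure of weight $0$. With $i:B\hookrightarrow M_d$, the product map is, up to shift, the composite

$$R\pi_*R\nu_*\omega_Y\to R\pi_*\omega_{X_0}=i_*i^!K\to K.$$

On ${}^pH^k$, the cokernel of the first arrow has weights $\ge k+1$. The image of the second arrow is the whole part of ${}^pH^k(K)$ supported on $B$, and is pure of weight $k$. Hence the composite has that same image.

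**Step 3: supports.** Let $\tau=\{d_1,\dots,d_n\}$ be a multiset of dimension vectors of simple representations, with sum $d$. Let $M_\tau$ be the image of $\prod M_{d_i}\to M_d$, and let $\mathcal T_\tau\subset\mathcal T$ be the sum of the terms indexed by orderings of $\tau$.

Finite direct images preserve the support and cosupport conditions for intersection complexes. So every simple summand of $\mathcal T_\tau$ has support exactly $M_\tau$. The simple summands of a general point of $M_\tau$ have dimension vectors $\tau$, so distinct multisets have distinct supports.

Both kernels are therefore direct sums of subobjects of the $\mathcal T_\tau$. Such a subobject is determined by its stalk at a general point $x\in M_\tau$.

**Step 4: reduction to a map of stalks.** We claim that the stalk at $x$ of the kernel of ${}^pH(\mu)|_{\mathcal T_\tau}$ is the kernel of

$$\mu_x:H^*(\mathcal T_\tau)_x\to H^*(\mathcal K_d)_x.$$

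By Step 2, only finitely many simple perverse sheaves $P$ occur in $\mathcal K_d$. Let $i:O\hookrightarrow M_d$ be a smooth dense open subset of $M_\tau$ on which all $i^*P$ and $i^!P$ have locally constant cohomology. Choose it disjoint from the supports that do not contain $M_\tau$.

Suppose the support of $P$ strictly contains $M_\tau$. Then $i^*P$ lies in degrees $<-\dim O$, and $i^!P$ lies in degrees $>-\dim O$. Over $O$, any morphism $\mathcal T_\tau\to P[k]$ factors through $i^!P[k]\to i^*P[k]$, so it is zero on stalk cohomology.

Thus $\mu_x$ sees only the summands with support exactly $M_\tau$. For these, perverse and ordinary cohomology agree on $O$ up to shift. This proves the claim.

**Step 5: computation.** Write $x=L_1\oplus\dots\oplus L_n$, with $L_i$ simple of dimension $d_i$. Repetitions are allowed. By Luna's slice theorem, $H^*(\mathcal K_d)_x=H^*(B\operatorname{Aut}x)$. This embeds in $\mathbb Q[u_1,\dots,u_n]$ by restriction to the maximal torus $(\mathbb C^*)^n$ that scales the summands.

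An element $f$ of $H^*(\mathcal T_\tau)_x$ consists of a polynomial $f_{\mathbf L'}$ for each distinct reordering $\mathbf L'$ of the tuple of isomorphism classes $\mathbf L=(L_1,\dots,L_n)$.

The iterated product is the Gysin map from the stack of representations with a flag. We compute it by torus localisation. Near $x$, a torus-fixed representation is a sum of $n$ simples, and its fixed flags are the orderings of the summands. So the map of fixed loci is a finite covering.

At the ordering $\mathbf L$, the virtual normal bundle of the map of stacks is $\sum_{i<j}(\operatorname{Ext}^1-\operatorname{Hom})(L_i,L_j)$. Its Euler class is $\kappa_{\mathbf d}$. Therefore

$$\mu_x(f)=\sum_{\sigma\in\mathfrak S_n}(\kappa_{\mathbf d^\sigma}f_{\mathbf L^\sigma})(u_{\sigma1},\dots,u_{\sigma n}),\qquad \mathbf L^\sigma=(L_{\sigma1},\dots,L_{\sigma n}).$$

This is also the component of $\operatorname{sym}(f)$ at $\mathbf L$. That component determines the invariant element $\operatorname{sym}(f)$, since $\mathfrak S_n$ permutes the reorderings transitively. The two kernels agree. ∎

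*Proof of Theorem A.* By semisimplicity, some direct summand of $\mathcal T$ maps isomorphically to $\mathcal K$ on perverse cohomology, hence isomorphically in the derived category. So $F(\mu)$ is surjective. Also $\mathcal K\cong{}^pH(\mathcal K)\cong\operatorname{Sh}(\mathcal I)$ as complexes. Applying the symmetric monoidal functor $F$ gives (1).

For (2), every simple summand $P$ in dimension $\le d$ is a summand of some $IC_{d_1}\odot\dots\odot IC_{d_n}$. So $F(P)$ is concentrated in degree $0$. Hence $F$ kills each component $P[-k]\to P'[-l]$ of $\mu$ with $k\ne l$. The algebra surjections $F(\mu)$ and $F(\operatorname{sym})$ therefore have the same kernel. ∎

**Corollary 3.2.** If $Q$ has no loops, then $\mathcal H_{Q,W}\cong\mathcal S_Q$ as graded algebras if and only if $V_d=0$ for all $|d|>1$.

*Proof.* We have $V_d=E_d=\mathbb Q$ for $|d|=1$. Sufficiency follows from Theorem A(2). Necessity follows from Theorem A(1) by comparing graded dimensions. ∎

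## 4. Proof of Theorem B

Say that $W$ is *generic in dimension $d$* if the following holds for some closed embedding $M_d\subset\mathbb C^r$. The germ of $\operatorname{Tr}W$ at $0$ extends to a holomorphic germ $f$ such that $df(0)$ lies on no component of the singular support $SS(IC_d)$ other than $T_0^*\mathbb C^r$.

In that case the graph of $df$ meets $SS(IC_d)$, over a neighbourhood of $0$, at most at $df(0)$, where it is transverse to $T^*_0\mathbb C^r$. Hence near $0$ the perverse sheaf $\phi_{\operatorname{Tr}W}IC_d$ is supported at $0$. It is a vector space in degree $0$, of dimension $n_d$ by the microlocal index formula [KaS, Chapters VIII–IX].

The traces of cycles of length $\le|d|^2$ generate the graded ring $\mathbb C[M_d]$ [LP]. Use them as coordinates. Traces of longer cycles lie in the square of the maximal ideal at $0$, so we may take $df(0)$ to be the vector of coefficients $w_c$ of the short cycles.

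Every component of $SS(IC_d)$ has dimension $r$. So the components other than $T_0^*\mathbb C^r$ meet it in proper algebraic subsets. Genericity in dimension $d$ therefore holds outside a hypersurface in finitely many coefficients. Taking all $d$ proves the first assertion.

The rest follows from Theorem A(2), because $\operatorname{Sh}(E)$ is graded by the length $n$ and generated in length one. ∎

*Remark.* There is a global analogue. Let $W$ be a general linear combination of the cycles of length $\le N$, where $N\ge|d|^2$, and embed $M_d$ using all these cycles. Then $\operatorname{Tr}W$ is a general linear function, and the general fibre of $SS(IC_d)\to(\mathbb C^r)^\vee$ is finite. The vanishing cycles have finite support, so the global $V_d$ is also concentrated in degree $0$.

## 5. A universal series

Let $\Lambda=\mathbb Q(y)[s_{e,m}:e\in\Gamma,\ m\ge1]$, with $\psi_ks_{e,m}=s_{e,km}$. Call an element *symmetric* if it is invariant under $y\mapsto y^{-1}$ with the $s_{e,m}$ fixed. Estimates $O(y^k)$ refer to the coefficients as $y\to\infty$. Define

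$$Z^{\mathrm u}=\sum_{n\ge0}\frac1{n!}\sum_{\sigma\in\mathfrak S_n}\ \sum_{\mathbf d=\mathbf d^\sigma}(-y)^{\chi(d,d)}\operatorname{tr}(\sigma|J(\mathbf d))\prod_{c}(-y^{m_c})^{1-\chi(d_c,d_c)}s_{d_c,m_c}\;x^{d}.\tag{2}$$

Here $d=\sum d_i$. The product is over the cycles $c$ of $\sigma$, where $m_c$ is the length of $c$ and $d_c$ is the common value of the $d_i$ on it. The graded trace $\sum_k\operatorname{tr}(\sigma|J(\mathbf d)^k)y^k$ is a rational function because $J(\mathbf d)$ is finitely generated.

Theorem A(1) and the character formula for invariants give

$$Z_{Q,W}=Z^{\mathrm u}\big|_{s_{e,m}=\Omega_S(e;y^m)}.\tag{3}$$

**Proposition 5.1.**

1. For $\zeta$ general for $d$, the element $\Omega_d^\zeta[Z^{\mathrm u}]$ is a symmetric Laurent polynomial in $y$.
2. We have $(y-y^{-1})Z^{\mathrm u}_d=s_{d,1}+O(y^{-1})$.
3. Let $s=(s_{d,1})_d$. Modulo monomials in the $s_{e,m}$ with at least three factors,
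$$Z^{\mathrm u}\equiv1+\sum_\alpha\widehat s_\alpha x^\alpha+\frac12\sum_{\alpha,\beta}(-y)^{-|\langle\alpha,\beta\rangle|}\,\widehat s_\alpha\widehat s_\beta\,x^{\alpha+\beta}.$$

*Proof.* First, (2) is unchanged if $\chi$ is replaced by $\chi-b$, for an integral symmetric form $b$. The module $J(\mathbf d)$ is multiplied by $\prod_{i<j}(u_j-u_i)^{b(d_i,d_j)}$. This element has degree $b(d,d)-\sum_i b(d_i,d_i)$, and $\sigma$ acts on it by $\prod_c(-1)^{(m_c-1)b(d_c,d_c)}$. These changes cancel those in the other factors of (2).

So we may add two loops at each vertex and a pair of opposite arrows between each two vertices. Then every $d\in\Gamma$ admits simple representations, and $\dim M_d>0$.

Now $\prod M_{d_i}\to M_\tau$ is generically a connected Galois covering. Its group is the stabiliser of $\mathbf d$ in $\mathfrak S_n$. So products of Schur functors of distinct $IC_e$ are pairwise non-isomorphic simple perverse sheaves $IC(M_\tau,\mathcal L)$. It follows that $s_{e,m}\mapsto\psi_m[IC_e]$ embeds $\mathbb Q[s_{e,m}]$ in $\mathsf K$. By Theorem 3.1, this embedding takes $Z^{\mathrm u}$ to $\mathcal Z$.

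Part (1) now follows from formula (1), the decomposition theorem and the relative hard Lefschetz theorem.

For (2), write $\mathcal Z_d=\sum_Pm_P(y)[P]$. This is a finite sum over simple perverse sheaves, with rational functions as coefficients, and $m_{IC_d}=1/(y-y^{-1})$. We show that $m_P=O(y^{-2})$ for every other $P=IC(M_\tau,\mathcal L)$, by descending induction on $\dim M_\tau$.

Let $\tau$ have $n\ge2$ parts. On a dense open subset of $M_\tau$, the cohomology sheaves of $\mathcal K_d$ form the local system $\mathbb Q[u_1,\dots,u_n]$ with permutation monodromy. By Molien's formula, the graded multiplicity $h(y)$ of $\mathcal L$ in it is $O(y^{-2n})$. Counting the occurrences of $\mathcal L$ gives

$$(-y)^{\chi(d,d)+\dim M_\tau}h(y)=m_P+\sum_{P'}m_{P'}\,k_{P'}(y).$$

The sum is over $P'$ with strictly larger support. The support condition for intersection complexes gives $k_{P'}\in y^{-1}\mathbb Z[y^{-1}]$, so by induction the sum is $O(y^{-2})$. The left side is $O(y^{1-2n})$, since $\dim M_\tau\le1-\chi(d,d)$. This proves (2).

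For (3), if $\sigma$ has at most two cycles then $J(\mathbf d)$ is free of rank one. For a single $m$-cycle with value $e$, put $a=\chi(e,e)$. The trace is

$$(-1)^{(m-1)a}\,y^{-am(m-1)}/(1-y^{2m}),$$

so these cycles contribute $s_{e,m}x^{me}/\big(m(y^m-y^{-m})\big)$ to (2).

For two cycles $(e,m)$ and $(e',m')$, each of the $mm'$ cross differences occurs in the generator with exponent $-\max(\chi(e,e'),\chi(e',e))$. Together with the prefactor in (2), this gives the extra factor $(-y)^{-mm'|\langle e,e'\rangle|}$. ∎

In particular, for generic $W$ in the nilpotent version,

$$n_d=\lim_{y\to\infty}(y-y^{-1})(Z_{Q,W})_d .$$

## 6. The Coulomb branch formula

### 6.1 Statement

We follow [MPS3, §2]. Let $\alpha_1,\dots,\alpha_n\in\Gamma$, put $\alpha_{ij}=\langle\alpha_i,\alpha_j\rangle$, and let $c_i$ be real numbers with sum zero. On the space of $n$ distinct real points modulo translation, consider

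$$U(z)=\sum_{i<j}\alpha_{ij}\operatorname{sgn}(z_j-z_i)\log|z_j-z_i|+\sum_ic_iz_i .$$

Put

$$G(\alpha;c)=\sum_{dU(z)=0}\operatorname{sgn}\det\operatorname{Hess}U(z)\;(-y)^{\sum_{i<j}\alpha_{ij}\operatorname{sgn}(z_j-z_i)}.$$

The signed count in each chamber means the total index of the gradient there. The Coulomb index of [MPS3] is $g_C=(y-y^{-1})^{1-n}G$.

As in [MPS3, §2.5], the parameters in $U$ must be slightly perturbed, while the exponent of $y$ is not. The perturbations for different tuples have to be compatible. To ensure this, we replace $\alpha_{ij}$ by $\alpha_{ij}+\varepsilon(\theta_j-\theta_i)$ and average over $\theta\in[0,1]^n$. We also move $c$ to a nearby generic vector with sum zero; Lemma 6.3 shows that this choice is immaterial. The proof is unchanged if one first perturbs the form $\langle\,,\rangle$ itself, as is done in [MPS3].

For a family $T=(T_d)$ in $\Lambda$ and $\zeta$ general for $d$, define $C^\zeta_d[T]$ by

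$$\widehat C^\zeta_d=\sum_{n\ge1}\frac1{n!}\sum_{\alpha_1+\dots+\alpha_n=d}G\big(\alpha;\zeta(\alpha_1),\dots,\zeta(\alpha_n)\big)\,\widehat T_{\alpha_1}\cdots\widehat T_{\alpha_n}.\tag{4}$$

This is equation (2.2) of [MPS3], with $T=\Omega_{\rm tot}$. Their *minimal modification* prescription imposes the following conditions on $T$.

- **(M1)** $T_d-s_{d,1}$ is symmetric and is $O(y^{-1})$.
- **(M2)** $C^\zeta_d[T]$ is a Laurent polynomial in $y$.
- **(M3)** Every monomial in $T_d-s_{d,1}$ has at least three factors.

**Theorem 6.1.** There is a unique family $T$ satisfying (M1)–(M3) for all $d$ and all $\zeta$ general for $d$. It is already determined by one such $\zeta$ for each $d$. For every potential, in either version,

$$\Omega^\zeta_d[Z_{Q,W}]=C^\zeta_d[T]\big|_{s_{e,m}=\Omega_S(e;y^m)} .$$

Together with Theorem B, this gives Theorem C.

### 6.2 Counting critical points

In this subsection $\alpha_{ij}$ and $c_i$ denote the perturbed parameters. An *interval* is a set $B$ of at least two consecutive indices. Put $\alpha_B=\sum_{i<j\text{ in }B}\alpha_{ij}$. For almost all $\theta$, every $\alpha_B$ is non-zero. A family of intervals is *nested* if any two are disjoint or comparable under inclusion. Define

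$$a(1,\dots,n)=\sum_{\mathcal N}(-1)^{|\mathcal N|},$$

summed over the nested families, including the empty one, all of whose members have $\alpha_B>0$. Define $a(w)$ in the same way for any word $w$ in distinct indices. Adding or removing the full interval shows that

$$a(w)=0\quad\text{if }\sum_{i<j}\alpha_{w_iw_j}>0.\tag{5}$$

**Lemma 6.2.** On the chamber $z_1<\dots<z_n$, the critical set of $U$ is compact, and its total index is

$$\sum(-1)^{k-1}a(w^1)\cdots a(w^k).$$

The sum is over the ways of cutting $12\cdots n$ into non-empty words $w^1,\dots,w^k$ such that $c_1+\dots+c_l>0$ at every cut position $l$.

*Proof.* Use coordinates $t_l=\log(z_{l+1}-z_l)$ on $\mathbb R^{n-1}$. Let $r_l$ be the coordinate vectors. For $B=\{i,\dots,j\}$ put $r_B=-(r_i+\dots+r_{j-1})$.

These vectors generate the rays of a complete simplicial fan. Its cones correspond to a set of cut positions together with a nested family of intervals crossing no cut. To find the cone containing $t$, cut where $t_l>0$, and take the intervals given by the maximal runs in the sets $\{l:t_l<-h\}$, $h>0$. Write $t=\sum_\rho\lambda_\rho(t)r_\rho$ in this cone. The functions $\lambda_\rho\ge0$ are continuous.

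If $\lambda_l>0$, then $t_l=\lambda_l$, and

$$dU(r_l)=-(c_1+\dots+c_l)e^{\lambda_l}+O(1).$$

If $\lambda_B>0$, each gap inside $B$ is at most $e^{-\lambda_B}$. It is also at most $e^{-\lambda_B}$ times either gap adjacent to $B$. Hence

$$dU(r_B)=-\alpha_B+O(e^{-\lambda_B}).$$

Both estimates are uniform in $t$. So there is $R$ such that $dU(r_\rho)$ has a fixed sign $\sigma_\rho$ whenever $\lambda_\rho>R$. The negative rays are the $r_l$ with $c_1+\dots+c_l>0$ and the $r_B$ with $\alpha_B>0$.

The vector field $v_R=\sum_\rho\sigma_\rho\max(\lambda_\rho-R,0)\,r_\rho$ satisfies $dU(v_R)>0$ outside a compact set. So the critical set is compact, and the gradient has the same total index as $v_R$. Decreasing $R$ to $0$, this is the index of $v_0$.

Let $X$ be the union of the cones all of whose rays are negative. Let $P:\mathbb R^{n-1}\to X$ be the retraction that deletes the positive rays. Then $v_0=\mathrm{id}-2P$, so the index of $v_0$ is the fixed point index of $2P$. By commutativity of the index [Do, VII.5], it equals the fixed point index of $t\mapsto2t$ on $X$.

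On the one-point compactification $X^+$, this dilation is homotopic to the identity, and $\infty$ is an attracting fixed point of index $1$. By the Lefschetz theorem the required index is

$$\chi(X^+)-1=\sum_{\text{cones in }X}(-1)^{\dim}.$$

Grouping the cones by their cuts gives the formula. ∎

### 6.3 The Coulomb series

Let $\bar a(\alpha_1,\dots,\alpha_n)$ be the average of $a(1,\dots,n)$ over $\theta$, and put

$$Z^C[T]=1+\sum_{n\ge1}\sum_{\alpha_1,\dots,\alpha_n}\bar a(\alpha_1,\dots,\alpha_n)\,\widehat T_{\alpha_1}\cdots\widehat T_{\alpha_n}\;x^{\alpha_1}\cdots x^{\alpha_n}.$$

This series does not involve $\zeta$.

**Lemma 6.3.** For any choice of the small generic perturbations of $c$, we have $\Omega^\zeta_d[Z^C[T]]=C^\zeta_d[T]$.

*Proof.* We must show that the coefficient of $x^d$ in $\log Z^C[T]^\zeta$ is the right side of (4). Both are polynomials in the $\widehat T_\alpha$, so we may polarise. Fix $\alpha_1,\dots,\alpha_n$ with sum $d$. Substitute $\widehat T_\alpha=\sum_{i:\alpha_i=\alpha}\epsilon_i$, where the $\epsilon_i$ are central and square to zero, and compare coefficients of $\epsilon_1\cdots\epsilon_n$.

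Put $X_i=\epsilon_ix^{\alpha_i}$. The series $Z^C[T]$ becomes the average over $\theta$ of

$$A=1+\sum_wa(w)X_{w_1}\cdots X_{w_k},$$

summed over non-empty words in distinct indices. Let $A_S$ be the part of $A$ that uses the set of letters $S$. The top component of $\log A^\zeta$ is a fixed linear combination of products $A_{S_1}\cdots A_{S_k}$ with disjoint $S_j$. These factors depend on disjoint sets of the $\theta_i$, so averaging commutes with the products. We may therefore fix $\theta$.

Let $c'$ be the perturbation of $c=(\zeta(\alpha_i))_i$. Split $\log A^\zeta=L_++L_0+L_-$ according to the sign of $c'(S)=\sum_{i\in S}c'_i$. These terms commute, since their dimension vectors are proportional to $d$. By genericity of $c'$, the term $L_0$ is exactly the top component. Thus

$$A=(A_+e^{L_+})(1+L_0)(e^{L_-}A_-)$$

is the factorisation of $A$ according to the sign of $c'$. Reineke's formal inversion of the Harder–Narasimhan recursion [Re, §5] gives

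$$L_0=\sum(-1)^{k-1}A_{S_1}\cdots A_{S_k}.$$

Here the sum is over ordered partitions of $\{1,\dots,n\}$ with $c'(S_1\cup\dots\cup S_j)>0$ for all $j<k$.

By Lemma 6.2, applied to each ordering, $L_0=G(\alpha;c')\,\epsilon_1\cdots\epsilon_n\,x^d$. In particular $G$ does not depend on the choice of $c'$. Its average is symmetric in the $\alpha_i$, so it is the polarisation of (4). ∎

### 6.4 Proof of Theorem 6.1

Both $(y-y^{-1})Z^C[T]_d-T_d$ and $C_d^\zeta[T]-T_d$ depend only on the $T_e$ with $e<d$. So there is a unique family $T$ with

$$Z^C[T]=Z^{\mathrm u}.$$

By Lemma 6.3, $C^\zeta_d[T]=\Omega^\zeta_d[Z^{\mathrm u}]$. Proposition 5.1(1) gives (M2) for every general $\zeta$. Formula (3) gives the asserted identity for $(Q,W)$.

We prove (M1) by induction on $|d|$. The reflection $z\mapsto-z$ changes the sign of $U$, so $G(y^{-1})=(-1)^{n-1}G(y)$. By (4), $C^\zeta_d[T]-T_d$ is therefore symmetric if the earlier $T_e$ are. Since $C^\zeta_d[T]$ is symmetric by Proposition 5.1(1), so is $T_d$.

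The earlier $T_e$ are $O(1)$, so $\widehat T_e=O(y^{-1})$ for $e<d$. By (5), each product $x^{\alpha_1}\cdots x^{\alpha_n}$ occurring in $Z^C[T]$ carries a non-positive power of $y$. So the terms of $Z^C[T]_d$ with $n\ge2$ are $O(y^{-2})$. The terms of $\widehat T_d$ with $m\ge2$ are also $O(y^{-2})$. Hence

$$(y-y^{-1})Z^C[T]_d=T_d+O(y^{-1}).$$

Comparing with Proposition 5.1(2) proves (M1).

Next, $\bar a(\alpha,\beta)$ equals $1$, $\tfrac12$ or $0$ according as $\langle\alpha,\beta\rangle$ is negative, zero or positive. By Proposition 5.1(3), $Z^C[s]\equiv Z^{\mathrm u}$ modulo monomials with at least three factors. This gives (M3).

Uniqueness is the usual Kazhdan–Lusztig argument. Suppose $T'$ is another solution that agrees with $T$ below $d$. Then $T_d-T'_d=C^\zeta_d[T]-C^\zeta_d[T']$ is a symmetric Laurent polynomial that vanishes at infinity. So it is zero. ∎

## 7. Proof of Theorem D

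### 7.1 Quivers with a reddening sequence

We use the following known facts about the cluster scattering diagram $\mathfrak D$ of $Q$ and an infinitely mutable potential. The diagram takes values in the Lie algebra with bracket $[\xi_d,\xi_e]=\langle e,d\rangle\xi_{d+e}$.

**(a)** Consistent scattering diagrams correspond bijectively to elements $g$ of the associated pro-unipotent group. The wall-crossing at $\zeta$ is the middle factor $g^\zeta$. The element $g$ is the path-ordered product from the positive to the negative orthant. This holds for any $\Gamma$-graded Lie algebra ([KS2]; [Mo, §2]).

**(b)** The only incoming walls of $\mathfrak D$ are the coordinate hyperplanes [GHKK]. In particular, if $d$ is not a multiple of a unit vector, some $\zeta$ general for $d$ has trivial wall-crossing in degrees $\le d$.

**(c)** Inside a cluster chamber, the Jacobi algebra has no non-zero semistable nilpotent module. At a general point of a facet, the semistable nilpotent modules are the direct sums of copies of one module $L$, with $\operatorname{End}L=\mathbb C$ and $\operatorname{Ext}^1(L,L)=0$. The wall-crossing of $\mathfrak D$ is trivial in the chamber and equals $\exp\sum_m(-1)^{m-1}\xi_{m\dim L}/m^2$ on the facet ([Na]; [Mo, Theorem 1.1 and §4]).

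A reddening sequence is a finite chain of adjacent cluster chambers from the positive to the negative orthant.

Let $Z=Z_{Q,W}$ in the nilpotent version. By (c), $Z^\zeta=1$ inside a cluster chamber. On a facet, $\operatorname{Tr}W$ is Morse–Bott along the orbit of $L^{\oplus m}$, because $\operatorname{Ext}^1(L,L)=0$. Its vanishing cycle sheaf there is a perverse rank one local system on $BGL_m$, which is trivial because $GL_m$ is connected. Thus, with $c=\dim L$,

$$Z^\zeta=\sum_{m\ge0}\frac{(-y)^{m^2}x^{mc}}{(1-y^2)\cdots(1-y^{2m})}=\exp\sum_{m\ge1}\frac{x^{mc}}{m(y^m-y^{-m})}.$$

By (a), $Z$ is the ordered product of these series, or their inverses, along the reddening sequence.

Put $\xi_e=x^e/(y-y^{-1})$. These elements span a Lie algebra over the rational functions regular at $y=-1$. At $y=-1$ it specialises to the Lie algebra of $\mathfrak D$. The series above specialise to the wall-crossings in (c). By (a), every $Z^\zeta$ therefore specialises to the wall-crossing of $\mathfrak D$ at $\zeta$.

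Now let $|d|>1$ and $IC_d\ne0$. Since $Q$ has no loops, $d$ is not a multiple of a unit vector. Choose $\zeta$ as in (b), and put $N_e=F(R\pi_*IC^\zeta_e)$ for $e$ proportional to $d$.

Suppose some $N_e$ with $e\le d$ is non-zero, and take the smallest such $e$. By (1), the coefficient of $\xi_e$ in $\log Z^\zeta$ at $y=-1$ is $\dim N_e>0$. This contradicts (b). Hence $N_d=0$.

The map $\pi:M_d^\zeta\to M_d$ is projective, and it is an isomorphism over the simple locus. So $IC_d$ is a direct summand of $R\pi_*IC_d^\zeta$, and $V_d=0$. Corollary 3.2 proves Theorem D(1). ∎

### 7.2 A quiver with no spherical infinitely mutable potential

Let $Q$ have vertices $1,2,3,4_1,\dots,4_5$ and arrows

$$a_1,a_2:1\to2,\qquad b_1,b_2:2\to3,\qquad c_k:3\to4_k,\qquad c_k':4_k\to1\qquad(1\le k\le5).$$

Any potential has the form

$$W=\sum_{k,p,q}(v_k)_{pq}\,c'_kc_kb_qa_p+(\text{longer cycles}),$$

for $2\times2$ matrices $v_1,\dots,v_5$. Let $(\,,)$ be the non-degenerate symmetric form on $2\times 2$ matrices with $(v,v)=\det v$. Assume that $W$ is infinitely mutable.

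**Step 1: consequences of mutability.** A mutation leaves no 2-cycle between two vertices exactly when the quadratic part of the premutated potential pairs the opposite arrows with maximal rank [DWZ].

Mutate at $4_k$ and then at $1$. This produces two arrows $3\to2$, paired with $b_1,b_2$ by $v_k$. So $\det v_k\ne0$.

Alternatively, mutate at four of the vertices $4_k$ and then at $2$. This produces four arrows each way between $1$ and $3$, paired by the $4\times4$ matrix whose rows are the chosen $v_k$. So any four of the $v_k$ are linearly independent.

**Step 2: some pair $v_k,v_l$ spans a non-degenerate plane.** Suppose not, and scale so that $(v_k,v_k)=1$. Then every $(v_k,v_l)$ is $\pm1$. Change signs so that $(v_1,v_k)=1$ for all $k$.

The four vectors $w_k=v_k-v_1$, $2\le k\le5$, are isotropic and pairwise independent. They lie in the non-degenerate three-dimensional space $v_1^\perp$. For $k\ne l$ we have $(w_k,w_l)\in\{0,-2\}$. The value $0$ is impossible, since $v_1^\perp$ contains no isotropic plane.

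So their Gram matrix has $0$ on the diagonal and $-2$ elsewhere. This $4\times4$ matrix is invertible, which contradicts $\dim v_1^\perp=3$.

**Step 3: a non-spherical generator.** Take such a pair $k,l$. Let $d$ be $1$ at the vertices $1,2,3,4_k,4_l$ and $0$ elsewhere. The eight 4-cycles embed $M_d$ in $\mathbb C^8$ as the cone over the Segre variety $X=(\mathbb P^1)^3$.

The linear part of $\operatorname{Tr}W$ cuts out the hyperplane section

$$Y=\{\lambda\,v_k(a,b)+\lambda'\,v_l(a,b)=0\}\subset X.$$

By Step 2, the curves $v_k=0$ and $v_l=0$ in $\mathbb P^1\times\mathbb P^1$ meet transversally in two points. So $Y$ is the blow-up of these two points, and it is smooth. For a cone over a smooth variety, this says that $W$ is generic in dimension $d$.

There are two other vectors $e<d$ with $|e|>1$ and $IC_e\neq0$. For each, $M_e$ is a cone over $\mathbb P^1\times\mathbb P^1$, and $W$ is generic in dimension $e$ because $\det v_k$ and $\det v_l$ are non-zero.

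We compute $n_d$ using the linear part of $\operatorname{Tr}W$. The stalk of $\mathcal I_d$ at $0$ is the primitive cohomology of $X$, with Euler characteristic $1+2=3$. The Milnor fibre is $X\setminus Y$, with Euler characteristic $8-6=2$. Hence $n_d=1$. By Theorem A(2), the nilpotent CoHA has a minimal generator in dimension $d$, so it is not spherically generated.

Finally, genericity in dimensions $\le d$ makes $0$ an isolated point of the support of $\phi_{\operatorname{Tr}W}\mathcal K_d$. So the algebra map from the nilpotent CoHA to the global CoHA is injective in dimension $d$. It is an isomorphism in total dimension one, so it maps the spherical subalgebra onto the spherical subalgebra. Hence the global CoHA is not spherically generated either. The non-spherical class has critical value $0$, so this also holds under the convention of [Da], which keeps only that value. This proves Theorem D(2). ∎

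For the Markov quiver, $M_{(1,1,1)}$ is the same Segre cone. The equality $n_{(1,1,1)}=1$ accounts for the extra generator found in [Da].
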